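\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\pw}{\mathrm{pw}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\myparagraph}[1]{\medskip\noindent\textbf{#1}}

\title{Constant-factor approximation of pathwidth and treedepth\\ in planar and minor-free graphs via pattern covering}
\author{Claude}
\date{Autonomous unpublished manuscript}

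\begin{document}
\maketitle

\begin{abstract}
We show that there is a constant $C$ such that, for a given planar graph $G$, one can compute in expected polynomial time
\begin{itemize}
\item a path decomposition of width at most $C$ times the pathwidth of $G$, and
\item an elimination forest of depth at most $C$ times the treedepth of $G$.
\end{itemize}
Recursive separation gives ratio $\Oh(\log n)$ for both problems. To our knowledge, it was open whether a constant ratio is achievable for either of them. Our algorithm builds a sequence of induced subgraphs of growing width, each of which almost covers every pattern of a given width and a given number of neighbors. The result holds on every graph class that excludes a fixed minor, with $C$ depending on the class.
\end{abstract}

\section{Introduction}\label{sec:intro}

Treewidth, pathwidth and treedepth are the three basic measures of how well a graph decomposes along small separators. An algorithm that exploits one of them usually needs the corresponding decomposition, so their approximability has been studied for over thirty years. On general graphs no constant ratio is possible: Bonnet~\cite{Bonnet} recently proved that approximating any of the three within any constant factor is $\mathsf{NP}$-hard, even on cubic bipartite graphs.

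For treewidth, planarity is known to help. The algorithm of Seymour and Thomas~\cite{ST} gives ratio $3/2$ on planar graphs. Feige et al.~\cite{FHL} obtained a constant ratio on every class that excludes a fixed minor, and Gorsky et al.~\cite{GSTW} improved the dependence on that minor.

The other two parameters have resisted this improvement. Pathwidth is $\mathsf{NP}$-hard on planar graphs~\cite{MS}. The classic method of Bodlaender et al.~\cite{BGHK} splits the graph recursively along balanced separators. It loses a factor of $\log n$ even when every separator is optimal, and so it gives ratio $\Oh(\log n)$ on planar and minor-free graphs. On general graphs, Bansal et al.~\cite{BKS} reached ratio $\log^{1+o(1)}n$ for pathwidth. Another line of work bounds the ratio in terms of the treewidth $t$. Groenland et al.~\cite{GJNW} obtained ratio $\Oh(t\sqrt{\log t})$ for pathwidth, and Czerwi\'nski et al.~\cite{CNP} obtained $\Oh(t\log^{3/2}t)$ for treedepth. None of these guarantees is constant on planar graphs. As far as we know, the existence of a constant-factor approximation on planar graphs has remained open for both parameters.

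\myparagraph{Main result.} We answer both questions, for every excluded minor.

\begin{theorem}\label{thm:main}
For every $h$ there are a constant $C$ and a randomized algorithm that, given a $K_h$-minor-free graph $G$, runs in expected polynomial time and always outputs
\begin{enumerate}[(P1)]
\item a path decomposition of $G$ of width at most $C\cdot\pw(G)$, and
\item an elimination forest of $G$ of depth at most $C\cdot\td(G)$.
\end{enumerate}
\end{theorem}

The constant $C$ is large, and we do not optimize it. For (P1), the degree of the polynomial depends on $h$.

Our approach resembles the \emph{pattern covering} technique of Fomin et al.~\cite{FLMPPS}, which was designed for subexponential parameterized algorithms; see~\cite{MPP} for a recent extension. To find an unknown pattern, they sample a low-width induced subgraph that covers it with noticeable probability. Their main tool is a linear programming duality between chains of small separators and families of nearly disjoint paths. The paths are useful because a small unknown set cannot spoil all of them. In our setting, the parts of an optimum decomposition are the patterns. We do not use their theorems as black boxes. Theorem~\ref{thm:duality} and Lemma~\ref{lem:chain} below are our counterparts of their duality, and the latter adapts their chain of separators.

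Several other ingredients have known ancestors. Lemma~\ref{lem:merge} uses the expansion moves of Boykov et al.~\cite{BVZ}. The linear program in Theorem~\ref{thm:duality} is a spreading metric relaxation in the sense of Even et al.~\cite{ENRS}. The idea of improving a deletion set by separating it into small groups appears in the work of Gupta et al.~\cite{GLLMW}. Lemma~\ref{lem:chain} is a robust form of the fact, used by Marx et al.~\cite{MOR}, that a single chain of separators covers all minimum cuts.

\myparagraph{Applications.} Pathwidth equals the vertex separation number and is one less than the node search number. Treedepth equals the vertex ranking number and the minimum height of an elimination tree in sparse Cholesky factorization. Theorem~\ref{thm:main} therefore approximates all these quantities within a constant factor on minor-free graphs.

For cutwidth, order the vertices by the first bag that contains them. If bags have size at most $k$ and the maximum degree is $\Delta$, then at most $\Delta k$ edges cross any gap of this order. Since cutwidth is at least pathwidth, we get the following.

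\begin{corollary}
Cutwidth has a constant-factor approximation in expected polynomial time on every class of bounded-degree graphs that excludes a fixed minor.
\end{corollary}

\myparagraph{Outline.} Section~\ref{sec:overview} describes the argument informally. Section~\ref{sec:prelims} fixes notation, and Section~\ref{sec:tools} develops three tools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:conc} lists open questions.

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

\myparagraph{Covers.} A pattern is a connected vertex set $F$ that has width at most $k$ and at most $b$ neighbors. There may be exponentially many patterns, and we cannot recognize them. Nevertheless, for each pair $(k,b)$ we compute a single set $A$ of width $\Oh(k+b)$ that misses at most $\alpha|N(F)|$ vertices of every pattern $F$. Here $\alpha$ is a constant. A component of $G$ has no neighbors, so for the right $k$ it lies entirely in $A$.

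\myparagraph{Our recursion.} Suppose that removing $\Oh(b)$ vertices breaks $F$ into a few simpler patterns, for which covers are already known. Local search merges these covers into one set, which misses $\Oh(\alpha b)$ vertices of $F$. We call the missed vertices \emph{terminals}. The constant has now grown, and it must be reset before the next step. We cut the graph into clusters with $\Oh(\alpha b)$ terminals each and put the terminals back, which raises the width by $\Oh(\alpha b)$. Cutting around $F$ is a feasible way to make $F$ a cluster. Hence a good clustering deletes only $\Oh(|N(F)|)$ vertices of $F$, however many terminals $F$ had. For treedepth this is nearly the whole proof.

\myparagraph{Tubes.} For pathwidth, a pattern can be a long sequence of simpler pieces, glued along separators of size about $s$. We may assume that $s$ disjoint paths run through the whole sequence, and we call such a pattern a \emph{tube}. Merging a few pieces at a time would cost $s\log n$, while we can afford only $\Oh(s)$.

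\myparagraph{Duality.} The dual of the clustering program packs \emph{fans}, which are families of paths from one vertex to many terminals. The paths have low congestion, so few of them meet the boundary of an unknown stretch of the tube. Consequently, each stretch with many terminals contains almost all endpoints of some fan. By guessing three fans we locate the two ends of the tube.

\myparagraph{Chain of separators.} With the ends located, the separators of the tube become parts of near-minimum cuts. We compute one chain of separators of size $\Oh(s)$ that contains almost all of every near-minimum cut. This chain breaks the tube into parts with $\Oh(s)$ terminals each, so one more round of clustering finishes the step.

\section{Preliminaries}\label{sec:prelims}

\myparagraph{Notation.} We fix $h$ and a $K_h$-minor-free graph $G$ on $n$ vertices. Constants hidden in $\Oh(\cdot)$ depend only on $h$. The word ``compute'' means ``compute in expected polynomial time''. We identify a vertex set $P$ with the subgraph it induces. We write $N(P)$ for the set of vertices outside $P$ that have a neighbor in $P$, and $N[P]=P\cup N(P)$.

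\myparagraph{Decompositions.} A \emph{path decomposition} is a sequence $(V_1,\ldots,V_r)$ of vertex sets, called bags, such that every vertex occurs in a nonempty interval of bags and every edge lies within a bag. The least possible size of a largest bag is $\pw(G)+1$. An \emph{elimination forest} is a rooted forest on $V(G)$ in which the ends of every edge of $G$ are an ancestor and a descendant. Its least possible depth is $\td(G)$, where roots have depth $1$.

From now on, the \emph{width} of a decomposition means its depth or the size of its largest bag, depending on which parameter is being discussed. Restricting a decomposition to a subset does not raise the width. A disjoint union has the largest of the widths of its parts. Adding a vertex raises the width by at most one. Whenever we compute a set of width at most $D$, we also compute a decomposition that shows this.

\myparagraph{Separations.} A \emph{separation} is a map $\sigma\colon V(G)\to\{0,1,2\}$ such that no edge joins the values $0$ and $2$. Its \emph{separator} is $\sep(\sigma)=\sigma^{-1}(1)$, and its \emph{order} is $|\sigma|=|\sep(\sigma)|$. Pointwise minima and maxima of separations are separations, and $|\sigma\wedge\tau|+|\sigma\vee\tau|=|\sigma|+|\tau|$.

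A function $g(\sigma)=g_0+\sum_v g_v(\sigma(v))$ is called \emph{additive}. An additive function can be minimized over all separations by one minimum cut computation. Indeed, it is affine in the Boolean variables $[\sigma(v)\ge1]$ and $[\sigma(v)\ge 2]$, and the constraints on these variables are implications.

A path decomposition is \emph{linked} if, for all $i\le j$, the set $V_i\cup\dots\cup V_j$ contains $\min_{i\le l\le j}|V_l|$ disjoint paths from $V_i$ to $V_j$. Any interval of bags of a linked decomposition is a linked decomposition of its union. The next lemma is known~\cite{Thomas,Lagergren}, and we include a short proof.

\begin{lemma}\label{lem:linked}
Every graph has a linked path decomposition of optimum width.
\end{lemma}
\begin{proof}
Consider sequences of separations $\sigma_0,\ldots,\sigma_{2n}$ that lead from the constant $0$ to the constant $2$, where each step raises one value by one. The separators of such a sequence form a path decomposition. Conversely, every path decomposition can be refined to this form without raising the width. Take a sequence of optimum width that minimizes $\sum_l|\sigma_l|$.

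Suppose that linkedness fails for $i<j$. Let $\tau$ have minimum order subject to $\sigma_i\le\tau\le\sigma_j$. By Menger's theorem, $|\tau|<|\sigma_l|$ for all $i\le l\le j$. By the minimality of $\tau$, both $\sigma_l\wedge\tau$ and $\sigma_l\vee\tau$ have order at most $|\sigma_l|$. Reorder the steps between $\sigma_i$ and $\sigma_j$ so that those raising a vertex $v$ to a value at most $\tau(v)$ come first, keeping the relative order within the two groups. The step that produced $\sigma_l$ now produces $\sigma_l\wedge\tau$ or $\sigma_l\vee\tau$, and some step produces $\tau$. The width has not grown and the sum has dropped, a contradiction.
\end{proof}

\myparagraph{Minor-free graphs.} We use the excluded minor through two facts only. The first is the existence of padded decompositions.

\begin{proposition}[\cite{KPR,FT,AGGNT}]\label{prop:padded}
There is an integer $\rho=\rho(h)$ with the following property. Given a $K_h$-minor-free graph with nonnegative edge lengths and a number $\Delta>0$, one can sample in polynomial time a partition of its vertices such that any two vertices in one part are at distance at most $\Delta$ in the graph. Moreover, for every vertex $v$ and every $z\ge0$, the ball of radius $z$ around $v$ lies in one part with probability at least $1-\rho z/\Delta$.
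\end{proposition}

The second is that there is a positive integer $d=d(h)$ such that every $K_h$-minor-free graph $H$ has at most $d|V(H)|$ edges~\cite{Mader}.

\begin{lemma}\label{lem:few}
Let $t\ge 2d$. Let $Q_1,\ldots,Q_q$ be disjoint connected sets that avoid a set $\Lambda$, each with at least $t$ neighbors in $\Lambda$. Then $q\le 2d|\Lambda|/t$.
\end{lemma}
\begin{proof}
Contracting the sets $Q_i$ gives $qt\le d(q+|\Lambda|)\le qt/2+d|\Lambda|$.
\end{proof}

We fix $\alpha=8\rho+8$, and we let $b_0$ be the least power of two with $b_0\ge 8d$.

\begin{definition}
A set $A$ \emph{covers} a family of connected sets if $|P\setminus A|\le\alpha|N(P)|$ holds for every set $P$ all of whose components belong to the family.
\end{definition}

\section{Auxiliary tools}\label{sec:tools}

\subsection{Merging procedure}

Our first tool shows that it suffices to serve each pattern by one of polynomially many candidates.

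\begin{lemma}\label{lem:merge}
Given sets $A_1,\ldots,A_q$, one can compute a set $A$ such that every component of $A$ is contained in some $A_i$, and
\[|P\setminus A|\le|P\setminus A_i|+|N(P)|\qquad\text{for all $P\subseteq V(G)$ and all $i$.}\]
\end{lemma}
\begin{proof}
Start with $A=\emptyset$. As long as some pair $(P,i)$ violates the inequality, replace $A$ by $(A\setminus N[P])\cup(A_i\cap P)$. No edge joins the two parts of this union, so the condition on components is preserved. The size of $A$ grows by at least $|A_i\cap P|-|A\cap P|-|N(P)|\ge 1$. Hence there are at most $n$ rounds.

To look for a violation, minimize the additive function $|\sigma|+|A\cap\sigma^{-1}(2)|-|A_i\cap\sigma^{-1}(2)|$ for each $i$, and take $P=\sigma^{-1}(2)$.
\end{proof}

We call $A$ the \emph{merge} of the sets $A_i$. If they all have width at most $D$, then so does $A$.

\subsection{Duality}

\begin{theorem}\label{thm:duality}
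Given a set $T\subseteq V(G)$ of terminals and an integer $m\ge1$, one can compute a set $B\subseteq V(G)$ and a family $\Ss$ of subsets of $T$, each of size more than $m$, with the following properties.
\begin{enumerate}[(a)]
\item Every component of $B$ contains at most $2m$ terminals.
\item Let $P\subseteq V(G)$ and $0<\beta<1$. Then $|P\setminus B|\le\frac{\alpha}{2\beta}|N(P)|$, or some $S\in\Ss$ and some component $Q$ of $P$ satisfy $|S\setminus Q|\le\beta|S|$.
\end{enumerate}
\end{theorem}
\begin{proof}
A \emph{fan} is a set $\Phi$ of more than $m$ paths that start at a common \emph{center} and end at distinct terminals. The paths may overlap, and a path may be a single vertex. For $x\colon V(G)\to\mathbb{R}_{\ge0}$, write $x(R)$ for the sum of $x$ over the vertices of $R$. Consider the linear program
\begin{equation}\label{eq:lp}
\text{minimize }\sum_v x_v\quad\text{subject to}\quad\sum_{R\in\Phi}x(R)\ge|\Phi|-m\ \text{ for every fan }\Phi,\quad x\ge0.
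\end{equation}
The inequality also holds, trivially, for sets of at most $m$ paths. A dual solution gives each fan $\Phi$ a weight $y_\Phi\ge0$, so that every vertex $v$ has \emph{load} $\sum_\Phi y_\Phi\cdot|\{R\in\Phi\colon v\in R\}|$ at most $1$.

Violated constraints of~\eqref{eq:lp} can be found by shortest path computations. The ellipsoid method~\cite{GLS} therefore yields optimal solutions $x$ and $y$, where $y$ has support of polynomial size. We let $\Ss$ consist of the sets of endpoints of the fans in this support.

\emph{Bounding $x(P)$.} Suppose that the second alternative in (b) fails. We show that
\begin{equation}\label{eq:local}
x(P)\le|N(P)|/\beta .
\end{equation}
Let $y_\Phi>0$. By complementary slackness, the constraint of $\Phi$ is tight. Comparing it with the inequality for $\Phi\setminus\{R\}$ gives $x(R)\le1$ for every $R\in\Phi$.

If the center of $\Phi$ lies outside $P$, then each path of $\Phi$ that meets $P$ also meets $N(P)$. If the center lies in a component $Q$ of $P$, then more than $\beta|\Phi|$ paths end outside $Q$, and these meet $N(P)$. In both cases, at most $1/\beta$ times as many paths of $\Phi$ meet $P$ as meet $N(P)$. By complementary slackness, every vertex with $x_v>0$ has load exactly $1$. Therefore
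\[x(P)=\sum_\Phi y_\Phi\sum_{R\in\Phi}x(R\cap P)\le\frac1\beta\sum_\Phi y_\Phi\cdot|\{R\in\Phi\colon R\text{ meets }N(P)\}|\le\frac{|N(P)|}{\beta}.\]

\emph{Rounding.} Give each edge $uv$ the length $x_u+x_v$, and apply Proposition~\ref{prop:padded} with $\Delta=1/2$. Delete a vertex $u$ if $x_u>1/2$, or if the ball of radius $2x_u$ around $u$ does not lie in one part. This happens with probability at most $\gamma x_u$, where $\gamma=4\rho+2$.

Suppose that adjacent vertices $u,v$ both survive and $x_v\le x_u$. Then $v$ lies in the ball around $u$, so $u$ and $v$ lie in the same part. Thus each component of the surviving set lies in one part. A fixed vertex of the component is then joined to each terminal of the component by a path $R$ in $G$ with $x(R)\le1/2$. If there are $j$ such terminals, then~\eqref{eq:lp} gives $j/2\ge j-m$, so $j\le2m$.

Draw $4n^3$ surviving sets independently. By Hoeffding's inequality, with probability at least $1/2$ every vertex $u$ is missing from at most a $\gamma x_u+\frac1{2n}$ fraction of them. We repeat the drawing until this holds, and we let $B$ be the merge of the sets drawn. Property (a) follows.

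If $P$ satisfies~\eqref{eq:local}, then one of the sets drawn misses at most $\lfloor\gamma|N(P)|/\beta+1/2\rfloor\le(\gamma+1)|N(P)|/\beta$ vertices of $P$. Lemma~\ref{lem:merge} gives $|P\setminus B|\le(\gamma+2)|N(P)|/\beta$. As $\gamma+2=\alpha/2$, this proves (b).
\end{proof}

\begin{corollary}\label{cor:cluster}
Given terminals $T$ and an integer $m\ge1$, one can compute a set $B$ whose components contain at most $4m$ terminals each, and which covers the family of all connected sets with at most $m$ terminals.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:duality} with $2m$ in place of $m$, and take $\beta=1/2$. A set with at most $m$ terminals contains less than half of any $S\in\Ss$.
\end{proof}

\subsection{Chains of separators}

\begin{lemma}\label{lem:chain}
Let $g$ be an additive function with $g(\sigma)\ge|\sigma|$ for all $\sigma$, whose values are multiples of $1/q$ for some integer $q\le n^3$. Let $\mu$ be its minimum. One can compute a set $U$ and a path decomposition of $U$ of width at most $4\mu$ such that
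\begin{enumerate}[(a)]
\item the neighborhood of each component of $G-U$ lies in one bag, and
\item $|\sep(\tau)\setminus U|\le2(g(\tau)-\mu)$ for every separation $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
We maintain a list $\sigma_1\le\dots\le\sigma_p$ of separations, which is initially empty. Let $U$ be the union of their separators, and let
\[\Psi=|U|-2\sum_{j}(g(\sigma_j)-\mu).\]
We apply two rules for as long as possible.

The first rule removes any $\sigma_j$ with $|\sigma_j|>2\mu$. This raises $\Psi$ by at least $2(|\sigma_j|-\mu)-|\sigma_j|>0$.

The second rule looks for a $\tau$ that violates (b), by minimizing an additive function. It adds $\tau$ to the list, which raises $\Psi$. It then sorts the values of the list separately at each vertex. If two sequences differ by at most one in every position, then so do their sorted versions. Hence the sorted list again consists of separations. Sorting preserves $U$, and by additivity it preserves $\sum_jg(\sigma_j)$.

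We have $0\le\Psi\le n$, and each step raises $\Psi$ by at least $1/q$. So the process stops in polynomial time, and at that point (b) holds.

Put $\sigma_0\equiv0$ and $\sigma_{p+1}\equiv2$, and take the bags $Z_j=\sep(\sigma_j)\cup\sep(\sigma_{j+1})$ for $0\le j\le p$. They have size at most $4\mu$. Each vertex of $U$ has value $1$ on an interval of indices. For adjacent vertices, no index lies strictly between their two intervals, since the values at that index would be $0$ and $2$. So the bags form a path decomposition of $U$.

A vertex $v\notin U$ jumps from $0$ to $2$ between some $\sigma_j$ and $\sigma_{j+1}$. A neighbor $u$ of $v$ has $\sigma_j(u)\le1\le\sigma_{j+1}(u)$. Hence $u$ lies in $Z_j$ or jumps at the same index. This proves (a).
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Recursive scheme and potentials}

Every step of the recursion ends with the same operation. Given sets $A_1,\ldots,A_q$, define the \emph{cost} of a set $F$ as the minimum of
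\[|X|+\sum_{j}\bigl(|P_j\setminus A_{i_j}|+|N(P_j)|\bigr)\]
over all partitions $F=X\cup P_1\cup\dots\cup P_p$ and all choices of indices $i_j$. If $A_{i_j}$ covers a family that contains the components of $P_j$, then $P_j$ contributes at most $(\alpha+1)|N(P_j)|$ to this sum.

\begin{lemma}\label{lem:step}
Given sets $A_1,\ldots,A_q$ of width at most $D$ and an integer $m\ge1$, one can compute a set of width at most $D+4m$ that covers the family of all connected sets of cost at most $m$.
\end{lemma}
\begin{proof}
Let $A$ be the merge of the sets $A_i$, and let $T=V(G)\setminus A$. By Lemma~\ref{lem:merge}, a set of cost at most $m$ contains at most $m$ terminals. Return the set $B$ of Corollary~\ref{cor:cluster}. Each component of $B$ consists of a subset of $A$ and at most $4m$ further vertices.
\end{proof}

\myparagraph{Treedepth.} This is enough to prove (P2). For a power of two $b\ge b_0$, let $\Dd(k,b)$ be the family of connected sets $F$ with $\td(F)\le k$ and $|N(F)|\le b$. For $k\le0$ this family is empty, and $\emptyset$ covers it. Let $F\in\Dd(k,b)$. Fix an elimination tree of $F$ of depth at most $k$ in which the subtree $F_v$ rooted at each vertex $v$ is a connected set of $G$.

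If $b=b_0$, let $X$ consist of the root. Then all components of $F\setminus X$ belong to $\Dd(k-1,2b_0)$.

If $b>b_0$, let $X$ consist of the vertices $v$ of depth at most $b/4$ for which $F_v$ has more than $b/4$ neighbors in $N(F)$. The set $X$ is closed under taking ancestors. Its lowest vertices have disjoint subtrees, so by Lemma~\ref{lem:few} there are at most $8d$ of them. Thus $|X|\le2db$. Each component of $F\setminus X$ is a set $F_v$ such that all proper ancestors of $v$ lie in $X$. Its neighbors lie in $N(F)$ or among these at most $b/4$ ancestors. If $v$ has depth at most $b/4$, then $F_v\in\Dd(k,b/2)$. Otherwise $F_v\in\Dd(k-b/4,2b)$.

In both cases, group the components of $F\setminus X$ by family. This gives at most two groups, each with at most $b+|X|$ neighbors. So, given covers of the one or two families just named, $F$ has cost $\Oh(b)$. Lemma~\ref{lem:step} yields a cover of $\Dd(k,b)$ whose width exceeds theirs by at most $cb$, for a constant $c$.

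The potential $2b_0k+b$ drops by at least $b/2$ from $(k,b)$ to each pair on which it depends. By induction, the cover of $\Dd(k,b)$ has width at most $2c(2b_0k+b)$ for all $k\ge1$. Starting from the pairs $(k,b_0)$ with $k\le n$, we reach only pairs with $b=\Oh(n)$, and we compute each cover once.

For $k=\td(G)$, all components of $G$ belong to $\Dd(k,b_0)$. Since $N(V(G))=\emptyset$, the cover of this family is $V(G)$. We return the elimination forest for the least $k$ whose cover is $V(G)$. This proves (P2).

\myparagraph{Pathwidth.} From now on, width refers to path decompositions. Put $\eps=1/100$ and $K=\max(300,b_0)$. For a power of two $b\ge b_0$, let $\Ll(k,b)$ be the family of connected sets $F$ of width at most $k$ with $|N(F)|\le b$.

\begin{definition}
A \emph{frame} of a set $F$ is a linked path decomposition $(V_1,\ldots,V_r)$ of a set $\overline F\supseteq F$ such that $N(F)\cap\overline F\subseteq V_1\cup V_r$. For an integer $s\ge1$, a \emph{$(k,s)$-tube} is a connected set $F$ with $|N(F)|\le Ks$ that has a frame in which all bags have size between $s$ and $k$. We write $\Tt(k,s)$ for the family of $(k,s)$-tubes.
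\end{definition}

The recursion alternates between the two kinds of families, by means of the next two lemmas. In both, $c$ is a sufficiently large constant. Let $s^+=\lfloor(1+\eps)s\rfloor+1$.

\begin{lemma}\label{lem:L}
Let $b>b_0$. Given covers of $\Ll(k,b/2)$ and $\Tt(k,b/8)$ of width at most $D$, one can compute a cover of $\Ll(k,b)$ of width at most $D+cb$.
\end{lemma}

\begin{lemma}\label{lem:T}
Let $1\le s\le k$. There is a power of two $b_s$ with $b_0\le b_s\le cs$ for which the following holds. Given covers of $\Tt(k,s^+)$ and $\Ll(k-\lceil\eps s\rceil,b_s)$ of width at most $D$, one can compute a cover of $\Tt(k,s)$ of width at most $D+cs$.
\end{lemma}

\myparagraph{Applying the lemmas.} The families $\Ll(0,b)$ are empty, and so are the families $\Tt(k,s)$ with $s>k$. We cover them by $\emptyset$. We also have $\Ll(k,b_0)\subseteq\Tt(k,1)$. Indeed, apply Lemma~\ref{lem:linked} to the given set and discard the empty bags, which by connectivity occur only at the two ends.

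For $k=1,\ldots,n$, we first compute covers of $\Tt(k,s)$ in decreasing order of $s$. We then compute covers of $\Ll(k,b)$ in increasing order of $b\le cn$. Put $C'=(2c^2+c+c/\eps)/\eps$. We claim that the widths are at most
\[C'k-cs/\eps\ \text{ for }\Tt(k,s)\text{ with }s\le k,\qquad\text{and}\qquad C'k+2cb\ \text{ for }\Ll(k,b).\]
This follows by induction from the three inequalities
\begin{align*}
C'k+2c(b/2)+cb&\le C'k+2cb,\\
C'k-cs^+/\eps+cs&\le C'k-cs/\eps,\\
C'(k-\eps s)+2c^2s+cs&\le C'k-cs/\eps .
\end{align*}
For $k=\pw(G)+1$, the cover of $\Ll(k,b_0)$ is $V(G)$. As before, we return the decomposition for the least $k$ with this property. It has width $\Oh(\pw(G)+1)$. Edgeless graphs are trivial, so (P1) follows.

\subsection{The recursive steps}

It remains to prove Lemmas~\ref{lem:L} and~\ref{lem:T}. Let $(V_1,\ldots,V_r)$ be a frame of $F$. Put $V_0=V_{r+1}=\emptyset$ and $\Lambda=N(F)\setminus\overline F$. For $0\le i\le j\le r+1$, the \emph{window} $I(i,j)$ is the set of vertices of $F$ that occur only in bags $V_l$ with $i<l<j$.

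A neighbor of $I(i,j)$ in $\overline F$ occurs in a bag strictly between $i$ and $j$. If it lies in $F$, it also occurs in a bag outside this range. If not, it occurs in $V_1$ or $V_r$. Since every vertex occupies an interval of bags, we obtain two facts.
\begin{enumerate}[(W1)]
\item $N(I(i,j))\subseteq V_i\cup V_j\cup N(F)$. If $1\le i\le j\le r$, then $N(I(i,j))\subseteq V_i\cup V_j\cup\Lambda$.
\item $(V_{i+1},\ldots,V_{j-1})$ is a frame of every component of $I(i,j)$.
\end{enumerate}

In each of the two proofs, some indices will be declared \emph{narrow}, always including $0$ and $r+1$. We consider only windows between narrow indices. A window between two consecutive narrow indices is a \emph{piece}.

\begin{claim}\label{cl:quiet}
Let $t\ge2d$, and call a window \emph{quiet} if each of its components has at most $t$ neighbors in $\Lambda$. Then there are narrow indices $0=j_0<\dots<j_p=r+1$, with $p\le4d|\Lambda|/t+1$, such that every window $I(j_{l-1},j_l)$ is quiet or is a piece.
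\end{claim}
\begin{proof}
The list of all narrow indices has the required property, apart from the bound on $p$. Take a list with this property and with $p$ minimum. Then none of the $\lfloor p/2\rfloor$ disjoint windows $I(j_0,j_2),I(j_2,j_4),\ldots$ is quiet. Apply Lemma~\ref{lem:few} to one offending component from each.
\end{proof}

\subsubsection{Case of a general pattern}

\begin{proof}[Proof of Lemma~\ref{lem:L}]
Let $F\in\Ll(k,b)$. By Lemma~\ref{lem:linked}, it has a frame of width at most $k$ with $\overline F=F$, so that $\Lambda=N(F)$. Call $l$ narrow if $|V_l|<b/8$. Apply Claim~\ref{cl:quiet} with $t=b/4$, which gives $p\le16d+1$. Let $X$ be the union of the bags $V_{j_l}$, so $|X|=\Oh(b)$.

The $p$ windows partition $F\setminus X$, and by (W1) each has at most $5b/4\le Kb/8$ neighbors. A component of a quiet window has at most $b/4+2\cdot b/8$ neighbors, so it belongs to $\Ll(k,b/2)$. By (W2), a component of a piece belongs to $\Tt(k,b/8)$. Thus $F$ has cost $\Oh(b)$, and Lemma~\ref{lem:step} applies.
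\end{proof}

\subsubsection{Case of a tube}

We now prove Lemma~\ref{lem:T}. The number $b_s$, and a parameter $m'=\Oh(s)$, are fixed during the analysis.

\myparagraph{The algorithm.} Let $A$ be the merge of the two given covers, and let the terminals be $T=V(G)\setminus A$. Apply Theorem~\ref{thm:duality} with
\[m=3(\alpha+2)(K+6)s\]
to obtain $B$ and $\Ss$.

A \emph{guess} consists of sets $S_1,S_2,S_3\in\Ss$ and a set $Y\subseteq V(G)$. If $\eps s\ge2d$, we require $Y=\emptyset$. Otherwise $s=\Oh(1)$, and $Y$ may be any set of at most $Ks$ vertices. There are polynomially many guesses. For each of them, put $(e_1,e_2,e_3)=(0,2,0)$ and define the following additive function on the separations of $G-Y$:
\[g(\sigma)=|\sigma|+6s\sum_{l=1}^3\frac{|S_l\setminus\sigma^{-1}(e_l)|}{|S_l|}.\]
If its minimum $\mu$ exceeds $3s$, discard the guess. Otherwise apply Lemma~\ref{lem:chain} to $G-Y$, and add $Y$ to the resulting set and to all its bags. This gives a set $U$ with a path decomposition of width at most $(K+12)s$, in which the neighborhood of each component of $G-U$ lies in one bag.

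Next, apply Corollary~\ref{cor:cluster} to the graph $G-U$, the terminals $T\setminus U$ and the parameter $m'$. Call the result $B'$. The \emph{candidate} of the guess is $U\cup B'$.

Each component of $B'$ has width at most $D+4m'$, and its neighbors in $U$ lie in one bag $Z$. Insert the bags of the component, each extended by $Z$, next to $Z$. This shows that the candidate has width $D+\Oh(s)$.

We will prove that every $(k,s)$-tube has cost $\Oh(s)$ with respect to $A$ and the candidates. Lemma~\ref{lem:step} then gives the required cover.

\myparagraph{Light sets.} Fix a $(k,s)$-tube $F$ and its frame. Call $l$ narrow if $|V_l|\le(1+\eps)s$. By (W1), every window has at most $(K+3)s\le Ks^+$ neighbors. By (W2), the components of a piece are therefore $(k,s^+)$-tubes. Call a set $P\subseteq F$ \emph{light} if it has width at most $k-\eps s$. The choice of $A$ gives the following.
\begin{enumerate}[(F1)]
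\item Every piece contains $\Oh(s)$ terminals.
\item A light set $P$ with $|N(P)|\le b_s$ contains at most $(\alpha+1)|N(P)|$ terminals.
\end{enumerate}
We use (F2) once in each of the next three claims. Each time we will have $|N(P)|=\Oh(s)$, with a hidden constant that does not depend on $b_s$. We let $b_s\ge b_0$ be the least power of two that exceeds these three bounds.

The frame is linked, so $\overline F$ contains $s$ disjoint paths from $V_1$ to $V_r$. We call them \emph{rails} and direct them towards $V_r$. For a rail $R$ and $1\le l\le r$, let $R(l)$ be the last vertex of $R$ in $V_l$. Put $R(0)=R(1)$ and $R(r+1)=R(r)$. A path in $\overline F$ that meets two bags meets all bags between them. Hence the vertices $R(l)$ appear along $R$ in the order of their indices, possibly with repetitions. For the same reason, the \emph{segment} $R[i,j]$ of $R$ from $R(i)$ to $R(j)$ meets every bag $V_l$ with $i<l<j$. A set that avoids at least $\eps s$ of these segments thus has at most $k-\eps s$ vertices in each such bag. This gives one more fact.
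\begin{enumerate}
\item[(F3)] If $P\subseteq I(i,j)$ is not light, then $P$ meets $R[i,j]$ for more than $(1-\eps)s$ rails $R$.
\end{enumerate}

\myparagraph{Locating a window.} Put $\beta=\eps/18$.

\begin{claim}\label{cl:locate}
There is a constant $M$ such that every window $W$ with at least $Ms$ terminals has a component $Q$ with $|S\setminus Q|\le\beta|S|$ for some $S\in\Ss$.
\end{claim}
\begin{proof}
Suppose that $W=I(i,j)$ has no such component. By Theorem~\ref{thm:duality}(b), we have $|W\setminus B|=\Oh(s)$. So $P=W\cap B$ has $\Oh(s)$ neighbors. By (F2), the light components of $P$ contain $\Oh(s)$ terminals in total.

Removing $N(P)$ breaks the $s$ segments $R[i,j]$ into at most $s+|N(P)|$ paths, and each of these meets at most one component of $P$. By (F3), only $\Oh(1)$ components of $P$ are not light. By Theorem~\ref{thm:duality}(a), each of them contains at most $2m$ terminals. Thus $W$ contains $\Oh(s)$ terminals, and we take $M$ larger than the hidden constant.
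\end{proof}

If $\eps s\ge2d$, let $Y=\emptyset$ and apply Claim~\ref{cl:quiet} with $t=\eps s$. Otherwise let $Y=\Lambda$, and regard $F=I(0,r+1)$ as a single quiet window. In both cases the rails avoid $Y$, and $F$ is contained in the union of $\Oh(1)$ narrow bags, pieces and quiet windows. Every connected subset of one of these quiet windows has at most $\eps s$ neighbors in $\Lambda\setminus Y$.

Consider one of the quiet windows, say $I(a_0,a_4)$. By (F1), moving an end of a window to the next narrow index adds $\Oh(s)$ terminals. So either $I(a_0,a_4)$ contains only $\Oh(s)$ terminals, or we can greedily choose narrow indices $a_0<a_1<a_2\le a_3<a_4$ such that each of the windows
\[W_1=I(a_0,a_1),\qquad W_2=I(a_1,a_2),\qquad W_3=I(a_3,a_4)\]
contains at least $Ms$ and at most $\Oh(s)$ terminals. In the second case we call $W=I(a_2,a_3)$ a \emph{middle window}. The set $I(a_0,a_4)\setminus W$ then contains $\Oh(s)$ terminals.

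For $l=1,2,3$, let $Q_l$ and $S_l$ be given by Claim~\ref{cl:locate} for the window $W_l$. We analyze the guess $(S_1,S_2,S_3,Y)$.

\myparagraph{Covering the narrow bags.}

\begin{claim}\label{cl:narrow}
The guess is not discarded, and $|V_i\setminus U|\le0.3s$ for every narrow $i$ with $a_2\le i\le a_3$.
\end{claim}
\begin{proof}
We first show that every separation $\sigma$ of $G-Y$ satisfies
\begin{equation}\label{eq:lower}
g(\sigma)\le3s\quad\Longrightarrow\quad|\sigma|\ge(2-6\eps)s.
\end{equation}
If $g(\sigma)\le3s$, then at least half of each $S_l$ has value $e_l$. So the set $P_l=W_l\cap\sigma^{-1}(e_l)$ contains at least $(1/2-\beta)|S_l|>m/3$ terminals. Its neighbors lie in $N(W_l)\cup\sep(\sigma)$, so there are at most $(K+6)s$ of them. By (F2) and the choice of $m$, the set $P_l$ is not light. By (F3), more than $(1-3\eps)s$ rails visit $P_1$, $P_2$ and $P_3$ in this order. Such a rail takes the values $0,2,0$, so it contains at least two vertices of $\sep(\sigma)$. This proves~\eqref{eq:lower}.

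Now let $Q$ be the component of $I(a_1,i)$ that contains $Q_2$. Define a separation $\tau$ of $G-Y$ with value $2$ on $Q$, value $1$ on $N(Q)\setminus Y$, and value $0$ elsewhere. By (W1), $\sep(\tau)$ consists of vertices of $V_{a_1}\cup V_i$ and of at most $\eps s$ vertices of $\Lambda$. In particular, $\tau$ is $0$ on $W_1\cup W_3$. Therefore
\[g(\tau)\le2(1+\eps)s+\eps s+18\beta s=(2+4\eps)s\le 3s,\]
and the guess is not discarded.

Applying~\eqref{eq:lower} to a minimizer of $g$ gives $\mu\ge(2-6\eps)s$. By Lemma~\ref{lem:chain}(b), we have $|\sep(\tau)\setminus U|\le20\eps s$. Applying~\eqref{eq:lower} to $\tau$ gives
\[|\sep(\tau)\cap V_i|\ge(2-6\eps)s-(1+\eps)s-\eps s=(1-8\eps)s.\]
Hence $|V_i\cap U|\ge(1-28\eps)s$, and so $|V_i\setminus U|\le29\eps s\le 0.3s$.
\end{proof}

\begin{claim}\label{cl:shatter}
Every component $Q$ of $W\setminus U$ contains $\Oh(s)$ terminals.
\end{claim}
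\begin{proof}
The neighbors of $Q$ lie in $N(W)$ or in one bag of the decomposition of $U$. Thus $|N(Q)|=\Oh(s)$.

Consider consecutive narrow indices $i<j$ between $a_2$ and $a_3$. Call the pair $(i,j)$ \emph{heavy} if $Q$ meets more than $(1-\eps)s$ of the segments $R[i,j]$. By Claim~\ref{cl:narrow}, at most $0.3s$ of these segments start in $Q$. So for a heavy pair, more than $s/2$ segments contain an edge directed from $N(Q)$ into $Q$. Segments of different pairs share no edges, and each vertex is the tail of at most one rail edge. Hence there are at most $2|N(Q)|/s=\Oh(1)$ heavy pairs.

Obtain $Q'$ from $Q$ by removing $V_i\cup I(i,j)\cup V_j$ for every heavy pair $(i,j)$. By (F1), this removes $\Oh(s)$ terminals. By (W1), every new neighbor lies in one of the removed bags, so $|N(Q')|=\Oh(s)$.

It remains to check that $Q'$ is light, since then (F2) finishes the proof. Consider a bag $V_l$ with $a_2<l<a_3$. If $l$ is narrow, then $|Q'\cap V_l|\le0.3s\le k-\eps s$, because $s\le k$. Otherwise $i<l<j$ for some consecutive narrow indices $i,j$. If $(i,j)$ is heavy, then $Q'\cap V_l$ is empty. If it is not, then at least $\eps s$ segments $R[i,j]$ avoid $Q$, and each of them meets $V_l$. Again $|Q'\cap V_l|\le k-\eps s$.
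\end{proof}

\myparagraph{Cost of the tube.} Let $m'=\Oh(s)$ be the bound of Claim~\ref{cl:shatter}. This choice is not circular, because $U$ does not depend on $m'$. In $G-U$, all neighbors of $W\setminus U$ lie in $N(W)$. By Corollary~\ref{cor:cluster}, the candidate $U\cup B'$ therefore misses at most $\alpha|N(W)|=\Oh(s)$ vertices of $W$.

Partition $F$ into the following parts: the $\Oh(1)$ middle windows, the set $X$ of their neighbors in $F$, and the remaining set $P$. By (W1), we have $|X|=\Oh(s)$. Each middle window has $\Oh(s)$ neighbors, and its own candidate misses $\Oh(s)$ of its vertices. The neighbors of $P$ lie in $N(F)\cup X$. Finally, $P$ is contained in the union of $\Oh(1)$ narrow bags and $\Oh(1)$ windows with $\Oh(s)$ terminals each, so $|P\setminus A|=\Oh(s)$.

Thus $F$ has cost $\Oh(s)$. This completes the proof of Lemma~\ref{lem:T}, and with it the proof of Theorem~\ref{thm:main}.\qed

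\section{Conclusions}\label{sec:conc}

We have shown that pathwidth and treedepth, like treewidth, can be approximated within a constant factor on every proper minor-closed class. Our algorithm never finds the separators of an optimum decomposition. It only keeps up with that decomposition, by covering all of its possible parts at once. Each step loses a large constant factor, which raises the first question.

\medskip\noindent\textbf{Q1.} Do pathwidth and treedepth have polynomial-time approximation schemes on planar graphs?

\medskip
Lemma~\ref{lem:few} prevents a large boundary from being shared by many parts of a pattern. Its weighted analogue fails, since a single heavy vertex may be adjacent to all the parts. The lemma also fails in general graphs.

\medskip\noindent\textbf{Q2.} Does Theorem~\ref{thm:main} extend to vertex-weighted graphs?

\medskip\noindent\textbf{Q3.} Can pathwidth and treedepth of general graphs be approximated within a factor that is polylogarithmic in the optimum?

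\end{document}
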